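# Instantons on Four-Manifolds and $L^2$-Cohomology of the Uhlenbeck Compactification

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $X$ be a closed oriented Riemannian four-manifold and $N(r,n)$ the moduli space of instantons of rank $r\ge 2$ on $X$ with fixed determinant and $c_2=n$. When $X$ is a projective surface $S$, irreducible instantons correspond to stable vector bundles (cf. [DK]). The space $N(r,n)$ carries a natural Riemannian metric, the $L^2$-metric. This metric is incomplete, since an instanton can shrink to a point along a path of finite length. Adding such limits gives the Uhlenbeck compactification $M^U(r,n)$, a very singular space.

For projective surfaces, Baranovsky [Ba] compared $M^U(r,n)$ with the Gieseker space $M^G(r,n)$. Under a condition which makes $M^G(r,n)$ smooth, he proved the following identity between shifted intersection homology Poincaré polynomials:
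$$
\frac{\sum_n q^nP_t(M^G(r,n))}{\sum_n q^nP_t(M^U(r,n))}
=\prod_{l\ge1}\frac{(1+t^{-1}q^l)^{b_1(S)}(1+tq^l)^{b_3(S)}}{(1-t^{-2}q^l)^{b_0(S)}(1-q^l)^{b_2(S)}(1-t^2q^l)^{b_4(S)}}. \tag{0.1}
$$
He explained it by an action of the oscillator algebra on $\bigoplus_nH^*(M^G(r,n))$, with space of vacuum vectors $\bigoplus_n IH^*(M^U(r,n))$. Following a remark of G. Moore, he also noted that the groups which occur in string theory are $L^2$-cohomology groups, and that in other situations these agree with intersection homology (cf. [Ch], [CGM]). The same expectation, on non-compact four-manifolds, underlies [Wi].

We prove that the two theories agree on a closed $X$, for all $r$ and $n$ and without any complex structure (Theorem 2.3). The only assumption is that no reducible or obstructed instantons occur, and this holds for all the moduli spaces of [Ba]. More precisely, *the $L^2$-harmonic forms on $N(r,n)$ are canonically isomorphic to $IH^*(M^U(r,n))$, the $L^2$ Stokes theorem holds, and the Hodge Laplacian has discrete spectrum.* In particular, (0.1) counts $L^2$-harmonic forms.

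The key result is a description of the metric itself (Theorem 2.1). *Near any point, $M^U(r,n)$ is a product of a Euclidean space and of hyperkähler cones of framed instantons on $\mathbb R^4$, up to a distortion of lengths arbitrarily close to one.* A single chart covers all the ways in which bubbles can collide or sit inside each other.

Groisser and Parker [GP] determined the behaviour of the metric for charge one on definite manifolds. Peng [Pe] estimated it near a single bubble. In rank two and arbitrary charge, Feehan [Fe] obtained upper bounds which give finite volume and diameter, and announced that the completion is the Uhlenbeck space. Continuity of gluing maps on Uhlenbeck closures is due to Feehan and Leness [FL], and charts on bubble tree compactifications are constructed in [Cn], [Qi]. To compute $L^2$-cohomology one needs two-sided bounds which are uniform over all bubble trees. To our knowledge these were not available.

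The gluing map used here is that of Taubes [Ta], except that we splice at one fixed radius and never look at the individual bubbles. We show that its differential is almost an isometry, and then obtain bijectivity from the homotopy lifting property of coverings. The passage from cones to intersection homology is Cheeger's method [Ch], adapted to our charts in the Appendix.

**Contents.** 1. Moduli spaces. 2. Conical charts and harmonic forms. 3. Correction of almost anti-self-dual connections. 4. The gluing map. 5. A covering argument. 6. Appendix: $L^2$-forms on conical spaces.

## 1. Moduli spaces.

Let $X$ be closed, connected and oriented. Fix $r\ge2$ and a Hermitian line bundle $L$ with a connection. Let $E_n$ be the Hermitian bundle of rank $r$ with determinant $L$ and $c_2=n$.

A *connection* $B$ is a unitary connection inducing the fixed one on $L$, and $F_B$ is the trace-free part of its curvature. Gauge transformations have determinant one. Over a ball we twist by an $r$-th root of $L$ and regard $B$ as an $SU(r)$-connection. We write $\Omega^0,\Omega^1,\Omega^+$ for $\mathfrak{su}(E_n)$-valued functions, one-forms and self-dual two-forms.

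An *instanton* is a connection $A$ with $F_A^+=0$, and $N(r,n)$ is the set of their gauge classes. The space
$$M^U(r,n)=\coprod_{s\ge0}N(r,n-s)\times Sym^sX$$
with the Uhlenbeck topology is compact and metrizable [DK, 4.4]. We stratify it by the multiplicities of the zero-cycle, as in [Ba]. Throughout the paper we impose the following

**Technical Condition.** For every $k\le n$ and every $[A]\in N(r,k)$, the operators $d_A:\Omega^0\to\Omega^1$ and $d_A^*:\Omega^+\to\Omega^1$ are injective.

Then $N(r,k)$ is empty or a manifold of real dimension $4rk+\mathrm{const}$, and it is orientable [Do]. Its tangent space at $[A]$ consists of the forms $v\in\Omega^1$ with $d_A^*v=d_A^+v=0$. The $L^2$-metric is given by the $L^2$-norm $\|v\|$.

**Examples.** (1) Let $S$ be a projective surface with a Kähler form in an ample class $H$. Assume, as in [Ba], that $\gcd(r,L\cdot H)=1$ and that either $K_S$ is trivial or $K_S\cdot H<0$. Then all instantons correspond to stable bundles $E$ with $H^2(End_0E)=0$, so the condition holds for all $n$ [DK, Chapter 6].

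(2) Let $X$ be simply connected with $b^+>0$, let $r=2$, and let $c_1(L)$ be non-zero modulo $2$. The condition holds for a generic metric [DK, 4.3].

Now let $\mathcal N(m)$ be the moduli space of $SU(r)$-instantons of charge $m$ on $S^4=\mathbb R^4\cup\infty$, framed at $\infty$. Put
$$\mathcal U(m)=\coprod_s\mathcal N(m-s)\times Sym^s\mathbb R^4,$$
again with the Uhlenbeck topology. We use the following consequences of the ADHM construction (cf. [DK, 3.4], [KN], [Mc], [NY]).

**(A1)** $\mathcal N(m)$ is a connected manifold of dimension $4rm$, dense in $\mathcal U(m)$. The derivative of a path of framed instantons through $I$ is uniquely of the form $v+d_I\zeta$, where $\zeta\to0$ at infinity, $v\in L^2(\mathbb R^4)$ and $d_I^*v=d_I^+v=0$. The $L^2$-metric is given by the Euclidean norm $\|v\|$.

**(A2)** $\mathcal U(m)$ is the hyperkähler quotient, at level zero, of a Euclidean space by $U(m)$. On $\mathcal N(m)$ the quotient metric is the $L^2$-metric. Thus $\mathcal N(m)$ is a Riemannian cone, whose radial function we denote by $|I|$. The vertex is the trivial connection with the cycle $m\cdot0$.

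**(A3)** For $m>0$ there is a metric product $\mathcal U(m)=\mathbb R^4\times\mathcal U_0(m)$, in which $\mathbb R^4\times\{\text{vertex}\}$ is the smallest stratum. The strata are the orbit type strata of the quotient, and they form a Whitney stratification [My].

## 2. Conical charts and harmonic forms.

Let $p=([A_0],Z)$ be a point of $M^U(r,n)$. Write $Z=\sum_{i=1}^lm_ix_i$ with the $x_i$ distinct, and put $s=\sum m_i$, $d=\dim N(r,n-s)$. Geodesic coordinates at $x_i$ identify cycles near $0\in\mathbb R^4$ with cycles near $x_i$.

**Theorem 2.1.** *For every $\epsilon>0$ there is a homeomorphism $\Phi$ from a neighbourhood of the vertex in*
$$\mathbb R^d\times\mathcal U(m_1)\times\dots\times\mathcal U(m_l)$$
*onto a neighbourhood of $p$, such that*

*(a) $\Phi$ sends the vertex to $p$ and preserves the zero-cycles;*

*(b) $\Phi$ restricts to a diffeomorphism of the top strata, and for all tangent vectors $v$*
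$$(1-\epsilon)|v|\le|d\Phi(v)|\le(1+\epsilon)|v|.$$

This theorem will be proved in Sections 3–5.

**Corollary 2.2.** *$N(r,n)$ has finite volume, and $M^U(r,n)$ is the disjoint union of the metric completions of its components.*

*Proof.* In a Riemannian cone over a connected manifold, two points of radius less than $\delta$ are joined by a path of length less than $3\delta$ passing near the vertex. So a sequence in $N(r,n)$ which converges to $p$ is Cauchy. On the other hand, paths which start near $p$ and leave the chart have length bounded below. Together with density and compactness, this identifies the completion. Finiteness of volume follows by induction on the codimension of the strata. $\Box$

Let $\mathcal L^\bullet$ be the complex of sheaves on $M^U(r,n)$ formed by the differential forms $\alpha$ on $N(r,n)$ such that $\alpha$ and the distribution $d\alpha$ are square integrable locally on $M^U(r,n)$. Its global sections form the maximal domain $Dom(d)$, and their cohomology is the $L^2$-cohomology $H^*_{(2)}$. Let $\mathcal H^*_{(2)}$ be the space of closed and coclosed $L^2$-forms. We use complex coefficients, and normalize the intersection complex $IC$ to be the constant sheaf in degree zero on the top stratum.

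**Theorem 2.3.** *(a) $\mathcal L^\bullet$ is isomorphic to $IC_{M^U(r,n)}$ in the derived category.*

*(b) Smooth compactly supported forms on $N(r,n)$ are dense in $Dom(d)$ for the graph norm.*

*(c) The associated self-adjoint operator $dd^*+d^*d$ has compact resolvent.*

*Consequently, for all $k$,*
$$\mathcal H^k_{(2)}(N(r,n))\simeq H^k_{(2)}(N(r,n))\simeq IH^k(M^U(r,n)).$$

*Proof.* By (A2) and (A3), the model in Theorem 2.1 is the product of $\mathbb R^{d+4l}$ and of the cone $\prod\mathcal U_0(m_i)$. The link of this cone is a compact stratified pseudomanifold, and the dimension $4(rs-l)$ of the cone is even. Hence $M^U(r,n)$ is a conical space in the sense of the Appendix, and Theorem 6.1 applies. $\Box$

The estimates also control the dependence on the metric $g$ of $X$.

**Proposition 2.4.** *The Technical Condition is open in $g$. If $g'$ is close enough to $g$ in $C^\infty$, the moduli spaces $N(r,n)$ for $g$ and $g'$ are related by a diffeomorphism which changes lengths by a factor between $1-\epsilon$ and $1+\epsilon$.*

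The proof is given at the end of Section 5. It follows that $\dim\mathcal H^k_{(2)}$ is constant along any path of metrics satisfying the Technical Condition.

Let us return to Example (1). The algebraic structure on $M^U(r,n)$ which is assumed in [Ba] is provided by [Li], [HL, 8.2] and [GSTW]. Theorem 2.3 together with [Ba, 3.7 and 4.2] gives

**Corollary 2.5.** *In the situation of Example (1), the space of vacuum vectors for the oscillator algebra in $\bigoplus_nH^*(M^G(r,n))$ is isomorphic, as a bigraded space, to $\bigoplus_n\mathcal H^*_{(2)}(N(r,n))$. The identity (0.1) holds with $P_t(M^U(r,n))$ replaced by*
$$P^{(2)}_t(N(r,n))=\sum_k t^{k-\dim_{\mathbb C}N(r,n)}\dim\mathcal H^k_{(2)}(N(r,n)).\qquad\Box$$

**Example.** For a K3 surface, $M^G(r,n)$ is deformation equivalent to $Hilb^{k(n)}(S)$, where $k(n)=rn-(r-1)L^2/2-r^2+1$ (cf. [Yo]). Therefore
$$\sum_nq^nP_t^{(2)}(N(r,n))=\prod_{l\ge1}(1-t^{-2}q^l)(1-q^l)^{22}(1-t^2q^l)\cdot\sum_{k(n)\ge0}q^nP_t(Hilb^{k(n)}(S)).$$
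For $r=2$ and $k(n)=2$, the spaces of $L^2$-harmonic forms of degrees $0,2,4,6,8$ have dimensions $1,22,254,22,1$. There are none in odd degrees.

**Remark.** Reducible and obstructed instantons are not treated here. In the Kähler case we do not prove that harmonic forms decompose by Hodge type.

## 3. Correction of almost anti-self-dual connections.

Except in Lemma 3.2, the manifold in this section may also be the unit sphere. Constants $C$ never depend on the connection, and they are uniform for nearby metrics. Given a connection $B$, put $\|\xi\|_1^2=\|\nabla_B\xi\|^2+\|\xi\|^2$. The inequalities of Kato and Sobolev give $\|\xi\|_{L^4}\le C\|\xi\|_1$.

Following [Ta], we use the norm
$$\|f\|_\sharp=\sup_y\int_X\frac{|f(x)|}{\mathrm{dist}(x,y)^2}\,dx,$$
which is scale invariant on two-forms. Let $\Delta\ge0$ be the scalar Laplacian and $G=(\Delta+1)^{-1}$. The kernel of $G$ is comparable to $\mathrm{dist}^{-2}$, so $\|f\|_\sharp$ is comparable to $\sup G|f|$. Schur's test with the function $|f|^{1/2}$ bounds the operator $|f|^{1/2}G|f|^{1/2}$ by $\sup G|f|$. With Kato's inequality this gives
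$$\int|f|\,|\xi|^2\le C\|f\|_\sharp\|\xi\|_1^2. \tag{3.1}$$

The next lemma is the only estimate we need on the curvature inside a cluster of bubbles. It rests on the Chern–Simons inequality which also gives the decay of curvature on necks (cf. [DK, 7.3]).

**Lemma 3.1.** *Every instanton satisfies $\|F_A\|_\sharp\le C(1+\|F_A\|^2)$.*

*Proof.* The Chern–Simons invariant of any connection $B$ on the unit sphere $S^3$ satisfies
$$\mathrm{dist}(cs(B),\mathbb Z)\le C\|F_B\|^2_{L^2(S^3)}.$$
Indeed, if $\|F_B\|$ is small there is a Coulomb gauge with $\|B\|_{W^{1,2}}\le C\|F_B\|$ (cf. [Uh]). Otherwise it suffices to note that the left side is at most $1/2$.

Fix $y\in X$, and let $R_0$ be half the injectivity radius. For $u\le\log R_0$, let $\mathcal E(u)$ be the integral of $|F_A|^2/8\pi^2$ over the ball of radius $e^u$ about $y$. Since $A$ is anti-self-dual, $\mathcal E(u)$ equals, up to sign and modulo $\mathbb Z$, the Chern–Simons invariant on the boundary. Rescaling the boundary to unit size, we get
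$$\mathrm{dist}(\mathcal E(u),\mathbb Z)\le C\mathcal E'(u).$$
Moreover, $\mathcal E'=0$ almost everywhere on the set where $\mathcal E$ is an integer. The Cauchy–Schwarz inequality on each sphere now gives
$$\int_{\mathrm{dist}(x,y)<R_0}\frac{|F_A|}{\mathrm{dist}(x,y)^2}\le C\int\sqrt{\mathcal E'}\,du\le C\int_0^{\|F_A\|^2/8\pi^2}\frac{d\mathcal E}{\sqrt{\mathrm{dist}(\mathcal E,\mathbb Z)}}\le C(1+\|F_A\|^2).$$
The rest of $X$ contributes at most $C\|F_A\|$. $\Box$

Recall the Weitzenböck formula on $\Omega^+$:
$$2d_B^+d_B^*\psi=\nabla_B^*\nabla_B\psi+\mathcal R\psi+F_B^+\cdot\psi. \tag{3.2}$$
Here $\mathcal R$ depends only on the metric. The possibly large form $F_B^-$ does not appear. We will need the inequalities
$$\|\psi\|_1\le\kappa\|d_B^*\psi\|\quad(\psi\in\Omega^+), \tag{3.3}$$
$$\|\xi\|_1\le\kappa\|d_B\xi\|\quad(\xi\in\Omega^0). \tag{3.4}$$
On the unit sphere $\mathcal R$ is positive. By (3.1) and (3.2), the inequality (3.3) holds there with a fixed $\kappa$ as soon as $\|F_B^+\|_\sharp$ is small. On $X$ we have

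**Lemma 3.2.** *Given $p=([A_0],\sum m_ix_i)$, there are $\kappa,\rho_0,\epsilon_0>0$ with the following property. Suppose that $\|F_B^+\|_\sharp\le\epsilon_0$, and that $|B-A_0|\le\epsilon_0$ outside the balls of radius $\rho_0$ about the $x_i$, for some identification of the bundles there. Then (3.3) and (3.4) hold.*

*Proof.* By (3.1) and (3.2), $\|\psi\|_1\le C(\|d_B^*\psi\|+\|\psi\|)$. Given $\theta>0$, for small $\rho_0$ there is a logarithmic cut-off $\chi$ which vanishes on the balls and has $\|d\chi\|_{L^4}+\|1-\chi\|_{L^4}\le\theta$. Since $d^*_{A_0}$ is injective,
$$\|\chi\psi\|\le C\|d_{A_0}^*(\chi\psi)\|\le C\|d_B^*\psi\|+C(\theta+\epsilon_0)\|\psi\|_1.$$
Also $\|(1-\chi)\psi\|\le C\theta\|\psi\|_1$. For small $\theta$ and $\epsilon_0$ this proves (3.3). The proof of (3.4) is the same. $\Box$

From now on $\kappa$ is fixed, and constants may depend on it. Put
$$\|\psi\|_*=\sup|\psi|+\big\|\,|\nabla_B\psi|^2\big\|_\sharp^{1/2}.$$
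The existence part of the next statement is due to Taubes [Ta]. We include a proof, since the uniqueness and the local bounds are needed in this precise form.

**Proposition 3.3.** *There are $\epsilon_1,\epsilon_2>0$ with the following properties. Call $B$* admissible *if it satisfies (3.3) and $\|F_B^+\|_\sharp<\epsilon_2$.*

*(a) For admissible $B$ there is a smooth $\psi=\psi(B)\in\Omega^+$ such that*
$$\tau(B):=B+d_B^*\psi$$
*is an instanton and $\|\psi\|_*\le C\|F_B^+\|_\sharp<\epsilon_1$. It depends smoothly and gauge equivariantly on $B$.*

*(b) There is no other solution with $\|\psi\|_*\le\epsilon_1$, even among those which are only defined and smooth outside a finite set.*

*(c) Bounds in $C^\infty$ for the connection form of $B$ on a ball give bounds in $C^\infty$ for $\psi$ on a smaller ball.*

*Proof. Step 1.* We show that $d_B^+d_B^*\psi=f$ implies $\|\psi\|_*\le C\|f\|_\sharp$. By (3.2) and Kato's inequality,
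$$(\Delta+1)|\psi|\le C(|f|+|\psi|+|F_B^+||\psi|).$$
Apply $G$ and absorb the last term. Since $\|\psi\|_\sharp\le C\|\psi\|_{L^4}$, we obtain $\sup|\psi|\le C(\|f\|_\sharp+\|\psi\|_1)$. By (3.3),
$$\|\psi\|_1^2\le\kappa^2\langle f,\psi\rangle\le C\|f\|_\sharp\sup|\psi|.$$
Hence $\sup|\psi|\le C\|f\|_\sharp$. To bound the gradient term, apply $G$ to the identity
$$|\nabla_B\psi|^2=(\nabla_B^*\nabla_B\psi,\psi)+\tfrac12|\psi|^2-\tfrac12(\Delta+1)|\psi|^2$$
and use (3.2) again.

*Step 2.* For $u\in[0,1]$ consider the equation
$$d_B^+a+(a\wedge a)^+=-uF_B^+,\qquad a=d_B^*\psi. \tag{3.5}$$
Step 1 gives $\|\psi\|_*\le C_0(\|F_B^+\|_\sharp+\|\psi\|_*^2)$. If $\epsilon_1\le1/(2C_0)$, every smooth solution with $\|\psi\|_*\le\epsilon_1$ therefore has $\|\psi\|_*\le2C_0\|F_B^+\|_\sharp$. We take $\epsilon_2<\epsilon_1/(2C_0)$.

The linearization of (3.5) is $\eta\mapsto d^+_{B+a}d_B^*\eta$. By (3.1) and (3.3), for small $\epsilon_1$,
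$$\langle d^+_{B+a}d_B^*\eta,\eta\rangle\ge\|d_B^*\eta\|^2-C\epsilon_1\|\eta\|_1\|d_B^*\eta\|\ge\tfrac12\kappa^{-2}\|\eta\|_1^2.$$
So this elliptic operator of index zero is invertible.

The difference $\eta$ of two solutions is annihilated by the same operator, with $a$ replaced by the mean of the two forms $a$. If the solutions are defined only outside a finite set, $\eta$ is still bounded and $\nabla_B\eta\in L^2$. The integration by parts is then justified by cut-offs $\chi$ with $\|d\chi\|\to0$. Thus $\eta=0$, which proves (b).

*Step 3.* In a coordinate ball rescaled to radius one, the components of $\psi$ satisfy $|\Delta\psi|\le C_1|\nabla\psi|^2+C_2$. Only $C_2$ depends on the bounds for $B$. Let $M$ be the maximum of $(1-|x|)|\nabla\psi(x)|$, attained at $x_0$, and suppose that $M\ge1$. For $\theta\le1/2$, the interior gradient estimate on the ball of radius $\theta(1-|x_0|)/M$ about $x_0$ gives
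$$M\le C(\epsilon_1/\theta+4C_1\theta)M+CC_2.$$
Choosing first $\theta$ and then $\epsilon_1$ small, we bound $M$. Elliptic regularity gives (c), for all the equations (3.5).

The set of $u$ for which (3.5) has a smooth solution with $\|\psi\|_*\le\epsilon_1$ contains $0$. It is open by Step 2 and closed by Step 3. This proves existence. The last assertions of (a) follow from uniqueness and the implicit function theorem. $\Box$

**Definition.** Let $B_j$ and $B$ be smooth connections, possibly on different bundles, and let $Z$ be an effective zero-cycle. We write $B_j\to(B,Z)$ if there are bundle isomorphisms outside a finite set $\Sigma\supset Supp\,Z$ such that

(i) $B_j\to B$ in $C^\infty$ on compact subsets of $X\setminus\Sigma$;

(ii) for large $j$, the relative second Chern number defined by the isomorphism at each $y\in\Sigma$ is the multiplicity of $y$ in $Z$.

For instantons this is Uhlenbeck convergence, by the Chern–Weil formula. The next statement is a version of the continuity theorem of [FL].

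**Proposition 3.4.** *If $B_j$ and $B$ are admissible and $B_j\to(B,Z)$, then $\psi(B_j)\to\psi(B)$ in $C^\infty$ on compact subsets of $X\setminus\Sigma$. Hence $\tau(B_j)\to(\tau(B),Z)$.*

*Proof.* By 3.3(c), every subsequence of $\psi(B_j)$ has a subsequence converging on $X\setminus\Sigma$. The limit solves the equation for $B$, and has $\|\psi\|_*\le\epsilon_1$ by Fatou's lemma. By 3.3(b) it equals $\psi(B)$. The same bundle isomorphisms then serve for $\tau(B_j)$. $\Box$

The main point is that $\tau$ almost preserves the length of an almost harmonic form.

**Proposition 3.5.** *Let $B$ be admissible and satisfy (3.4). Suppose that $\|F_B^+\|_\sharp\le\theta$ with $\theta$ small, and that $v\in\Omega^1$ satisfies*
$$|\langle v,d_B\xi+d_B^*\eta\rangle|\le\theta\|v\|(\|\xi\|_1+\|\eta\|_1)\quad\text{for all }\xi\in\Omega^0,\ \eta\in\Omega^+. \tag{3.6}$$
*Then the derivative of $[\tau(B+uv)]$ at $u=0$ has length $(1+O(\theta))\|v\|$ in the $L^2$-metric.*

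*Proof.* Put $A=\tau(B)$ and denote derivatives in $u$ by a dot. By (3.1), the operators $d_A,d_A^*$ differ from $d_B,d_B^*$ by $O(\theta)$, as operators from the norm $\|\cdot\|_1$ to $L^2$. Since $\sup|\psi|=O(\theta)$,
$$\|\dot A-v-d_B^*\dot\psi\|\le C\theta\|v\|.$$
Now $d_A^+\dot A=0$. Pairing with $\dot\psi$ gives
$$0=\langle\dot A,d_A^*\dot\psi\rangle=\langle v,d_B^*\dot\psi\rangle+\|d_B^*\dot\psi\|^2+O(\theta)(\|v\|+\|\dot\psi\|_1)\|\dot\psi\|_1.$$
By (3.3) and (3.6) we get $\|\dot\psi\|_1\le C\theta\|v\|$. Therefore $\|\dot A-v\|\le C\theta\|v\|$.

Using (3.6) and (3.4), we then find
$$|\langle\dot A,d_A\xi\rangle|\le C\theta\|v\|\,\|\xi\|_1\le C\theta\|v\|\,\|d_A\xi\|.$$
So the component of $\dot A$ along the gauge orbit has norm $O(\theta)\|v\|$. $\Box$

## 4. The gluing map.

*Beginning of the proof of Theorem 2.1.* We may assume that $s>0$. Near each $x_i$ choose oriented geodesic coordinates $x$ and a trivialization of $E_{n-s}$. Inequalities on $|x|$ will refer to each of these charts.

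Identify $\mathbb R^d$ isometrically with the space of harmonic forms at $A_0$. Choose a smooth family of instantons $A_t$, for $t$ near $0\in\mathbb R^d$, whose derivative at $0$ is the identity. It is a chart of $N(r,n-s)$. Let $\alpha_t$ be the connection form of $A_t$ near $x_i$.

We will choose, in this order, a small closed ball $T$ about $0\in\mathbb R^d$, a small radius $\rho$, and a small $\delta$. The symbol $o(1)$ denotes a quantity which these choices make uniformly as small as we wish.

Fix radial cut-offs $\beta,\gamma$ depending on $x/\rho$. The function $\beta$ is $0$ for $|x|\le\rho$ and $1$ for $|x|\ge2\rho$. The function $\gamma$ is $1$ for $|x|\le\rho/4$ and $0$ for $|x|\ge\rho/2$.

**Definition.** Let $J=(J_1,\dots,J_l)$ be connections on $S^4$, trivialized over $|x|\ge\rho$, with connection forms $\alpha_{J_i}$ there. The connection $A_t\#J$ on $X$ is given by
$$J_i\ \text{ on }|x|\le\rho,\qquad(1-\beta)\alpha_{J_i}+\beta\alpha_t\ \text{ on }\rho\le|x|\le2\rho,\qquad A_t\ \text{ elsewhere}.$$

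Unless stated otherwise, a framed instanton $I$ is trivialized on $S^4\setminus0$ by parallel transport of its frame along the rays from $\infty$. For a tangent vector $v$ as in (A1), the derivative of $\alpha_I$ has no radial component. Hence it equals
$$\dot\alpha_I=v+d_I\zeta,\qquad\zeta(x)=\int_1^\infty v_{ux}(x)\,du.$$

**Lemma 4.1.** *Fix $\rho$. Let $I\in\mathcal N(m)$ tend to the vertex, and let $v$ be a unit tangent vector at $I$. Then $\alpha_I\to0$ in $C^\infty$ on compact subsets of $S^4\setminus0$. Moreover, $v\to0$ in $L^2(|x|\ge\rho/4)$, and $\zeta\to0$ in $C^1$ on $\rho/4\le|x|\le2\rho$.*

*Proof.* The first assertion follows from the definition of the topology.

On $\mathbb R^4$ the equations $d_I^*v=d_I^+v=0$ form the Dirac equation for a negative spinor with values in $\mathbb C^2\otimes\mathfrak{su}(E)$. By conformal covariance, $\hat v=(1+|x|^2)^{3/2}v$ solves the Dirac equation on the round $S^4\setminus\infty$. Its $L^2$-norm is bounded. A square integrable solution extends across a point, because there are cut-offs with $\|d\chi\|\to0$. By elliptic regularity, $\hat v$ is bounded in $C^\infty$ on compact subsets of $S^4\setminus0$. So, with constants depending on $\rho$,
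$$|v|\le C|x|^{-3},\qquad|\nabla v|\le C|x|^{-4}\qquad(|x|\ge\rho/4).$$
Any limit of the forms $v$ is an $L^2$ solution for the trivial connection on $\mathbb R^4\setminus0$. It extends across $0$, and its components are $L^2$ harmonic functions, so it vanishes. The lemma follows by dominated convergence. $\Box$

Consider the compact set and its top stratum
$$W=T\times\prod_i\{I\in\mathcal U(m_i):|I|\le\delta\},\qquad W^\circ=W\cap\Big(T\times\prod_i\mathcal N(m_i)\Big).$$
For small $\delta$, all cycles of points of $W$ lie in $|x|<\rho/4$.

We identify $\mathbb R^4\cup\infty$ with the unit sphere by the stereographic coordinate $x/\rho$. For two-forms restricted to $|x|\le2\rho$, the norms $\|\cdot\|_\sharp$ of $X$ and of this sphere are uniformly comparable. The following two observations will be used several times.

**(E1)** On $|x|\le2\rho$, the self-dual parts of a form $F$ for the metric of $X$ and for the Euclidean metric differ by at most $C\rho^2|F|$.

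**(E2)** If a connection form satisfies $\rho|\alpha|+\rho^2|\nabla\alpha|=o(1)$ on an annulus inside $|x|\le2\rho$, then its curvature on that annulus has norm $\|\cdot\|_\sharp=o(1)$.

**Proposition 4.2.** *For $(t,I)\in W^\circ$ the connection $B=A_t\#I$ satisfies (3.3), (3.4) and $\|F_B^+\|_\sharp=o(1)$. The map*
$$\Phi:W^\circ\to N(r,n),\qquad\Phi(t,I)=[\tau(A_t\#I)],$$
*extends to a continuous map $\Phi:W\to M^U(r,n)$ which preserves the zero-cycles.*

*Proof.* The form $F_B^+$ vanishes for $|x|\ge2\rho$. On the annuli it is estimated by (E2) and Lemma 4.1, and on the balls by (E1) and Lemma 3.1 for the sphere. Lemma 3.2 then gives the two inequalities.

Suppose that points $(t_j,I_j)\in W^\circ$ converge to a point of $W$ with parameter $t$, instantons $I$ and cycle $Z'$. Then $A_{t_j}\#I_j\to(A_t\#I,Z')$. The limit connection is admissible, by Fatou's lemma and Lemma 3.2. By Proposition 3.4, $\Phi(t_j,I_j)$ converges to $([\tau(A_t\#I)],Z')$, which does not depend on the sequence. Since $W^\circ$ is dense, this defines the continuous extension. $\Box$

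**Proposition 4.3.** *On $W^\circ$ one has $|d\Phi(v)|=(1+o(1))|v|$. In particular, $\Phi$ is a local diffeomorphism there.*

*Proof.* Let $v=(v_0,v_1,\dots,v_l)$ be a unit vector at $(t,I)$. We regard $v_0\in\mathbb R^d$ as a harmonic form at $A_0$, so that $\dot A_t=v_0+o(1)$ in $C^0$. In a suitable gauge the derivative $v'$ of $B=A_t\#I$ is
$$v_i+d_{I_i}((1-\gamma)\zeta_i)\ \text{ on the balls},\qquad(1-\beta)\dot\alpha_{I_i}+\beta\dot\alpha_t\ \text{ on the annuli},\qquad\dot A_t\ \text{ elsewhere}.$$
Let $\beta_0$ equal $\beta(x/2)$ in each chart and $1$ elsewhere. Put
$$v''=\beta_0v_0+\sum_{i\ge1}\gamma v_i.$$
The form $v_0$ has norm $o(1)$ on $|x|\le4\rho$. Together with Lemma 4.1, this shows that $\|v'-v''\|=o(1)$ and $\|v''\|=1+o(1)$.

It remains to check (3.6) for $v''$ with $\theta=o(1)$. On the support of $\beta_0$ we have $B=A_0+o(1)$. Since $v_0$ is orthogonal to $d_{A_0}(\beta_0\xi)+d_{A_0}^*(\beta_0\eta)$,
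$$|\langle\beta_0v_0,d_B\xi+d_B^*\eta\rangle|\le\big(C\|v_0\|_{L^2(Supp\,d\beta_0)}\|d\beta_0\|_{L^4}+o(1)\big)(\|\xi\|_1+\|\eta\|_1).$$
The norm $\|d\beta_0\|_{L^4}$ is bounded independently of $\rho$, so the coefficient is $o(1)$.

On the support of $\gamma$ we have $B=I_i$. Identify there the self-dual forms of the two metrics by projection. The metrics differ by $O(\rho)$ in $C^1$, so passing to the Euclidean one changes the pairing with $\gamma v_i$ by $O(\rho)(\|\xi\|_1+\|\eta\|_1)$. The same computation now applies to $\gamma v_i$, because $v_i$ has norm $o(1)$ on the support of $d\gamma$.

Thus $v'$ satisfies (3.6) with $\theta=o(1)$, and Proposition 3.5 gives the estimate. Both manifolds have dimension $d+4rs$. $\Box$

## 5. A covering argument.

In this section we write $N=N(r,n)$. Let $\partial W$ be the part of $W$ where $t\in\partial T$ or some $|I_i|=\delta$. Put
$$K=\{([A_t],Z):t\in\tfrac12T\}\subset M^U(r,n).$$

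**Lemma 5.1.** *The set $\Phi(\partial W)$ does not meet $K$. The fiber $\Phi^{-1}(p)$ is a single point $w_0=(t_0,\text{vertex})$, with $t_0$ interior to $T$.*

*Proof.* Since $\Phi$ preserves cycles, a point mapping to $K$ has the form $(t,\text{vertex})$. Its image is $(\varphi(t),Z)$, where $\varphi(t)=[\tau(A_t\#\Theta)]$ and $\Theta$ is the collection of trivial connections.

If $\rho\to0$ and $t\to t'$, then $A_t\#\Theta\to(A_{t'},0)$. By Proposition 3.4, $\varphi$ converges uniformly to the identity in the chart $t$. This proves the first assertion. It also shows that $\varphi:T\to\mathbb R^d$ has degree one at $0$.

The proof of Proposition 4.3, with all charges equal to zero, shows that $\varphi$ is a local diffeomorphism. Its Jacobian has constant sign on $T$, so $0$ has exactly one preimage. (For $d=0$ it is enough that $[A_0]$ is isolated.) $\Box$

Let $V=M^U(r,n)\setminus\Phi(\partial W)$. This is an open neighbourhood of $K$. Since $W$ is compact and $\Phi^{-1}(N)=W^\circ$, the map
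$$\Phi:\Phi^{-1}(V\cap N)\to V\cap N \tag{5.1}$$
is a proper local diffeomorphism. So it is a covering, possibly empty over some components. To find a section near $p$, it suffices to find one up to homotopy. This requires no further estimates of derivatives.

**Lemma 5.2.** *There are an open neighbourhood $V'\subset V$ of $p$ and a continuous map $\Psi:V'\cap N\to W^\circ$ such that $\Phi\Psi$ is homotopic, inside $V\cap N$, to the inclusion.*

*Proof.* To each $[A]\in N$ near $p$ we attach a path of connections on $X$, starting at $A$, along which $\|F^+\|_\sharp=o(1)$. The required closeness of $[A]$ to $p$ may depend on $\rho$ and $\delta$.

*Step 1.* Let $X_\rho$ be the complement of the balls $|x|<\rho/8$. For small $\rho$, the connection $A_0$ has no non-zero parallel section of $\mathfrak{su}(E_{n-s})$ on $X_\rho$, since cutting off such a section would contradict (3.4). So the stabilizer of $A_0$ on $X_\rho$ is the centre of $SU(r)$.

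Apply the slice theorem on $X_\rho$. For $[A]$ near $p$ it gives an identification of bundles over $X_\rho$ in which
$$A=A_0+b,\qquad d_{A_0}^*b=0,\qquad *b|_{\partial X_\rho}=0,$$
with $b$ small. The identification is unique up to the centre, which has no effect on what follows, and depends continuously on $A$. As $[A]\to p$ we have $b\to0$ in $C^\infty$. The identification differs from the ones in the definition of convergence by gauge transformations tending to the centre, and these extend over the balls.

*Step 2.* Define a connection $J_i$ on $S^4$ to be $A$ on $|x|\le\rho/4$, and to be given by the form $\gamma(\alpha_0+b)$ on $|x|\ge\rho/4$. It is trivial for $|x|\ge\rho/2$, and its bundle has charge $m_i$.

The first part of our path is the straight segment from $A$ to $A_0\#J$. Along it, $F^+$ vanishes for $|x|\le\rho/4$. It is estimated by (E2) on $\rho/4\le|x|\le2\rho$, and is $o(1)$ in $C^0$ elsewhere.

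*Step 3.* By (E1), (E2) and Lemma 3.1 for $A$, we have $\|F_{J_i}\|_\sharp\le C$ and $\|F_{J_i}^+\|_\sharp=o(1)$ on the sphere. So $J_i$ is admissible there. Put
$$I_i=\tau(J_i)=J_i+a_i,$$
and frame it at $\infty$ by the given trivialization. We have $\big\|\,|a_i|^2\big\|_\sharp=o(1)$. By 3.3(c) and interpolation, $a_i$ is also $o(1)$ in $C^3$ on the hemisphere $|x|\ge\rho$.

The second part of the path is $A_0\#(J+ua)$, $0\le u\le1$, formed with the given trivializations. Note that
$$F_{J_i+ua_i}=(1-u)F_{J_i}+uF_{I_i}+(u^2-u)\,a_i\wedge a_i.$$
By Lemma 3.1 this form is bounded in $\|\cdot\|_\sharp$, and its Euclidean self-dual part is $o(1)$. So (E1) and (E2) give $\|F^+\|_\sharp=o(1)$ on $X$.

*Step 4.* On the hemisphere, the given trivialization of $I_i$ differs from the radial one by $\exp\eta_i$, where $\eta_i(\infty)=0$ and $\eta_i=o(1)$ in $C^2$. The third part of the path splices $A_0$ with the $I_i$, using the trivializations rotated by $\exp(u\eta_i)$. The same estimate holds. The path ends at $A_0\#I$ in the sense of Section 4, and we put $\Psi([A])=(0,I)$.

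*Step 5.* Denote the whole path by $B_u(A)$. By Lemma 3.2 it consists of admissible connections. So $[\tau(B_u(A))]$ is a homotopy in $N$ which starts at the inclusion.

The construction also applies to $A_0$ itself, with $b=0$ and all charges zero. As $[A]\to p$, we have $J_i(A)\to(J_i(A_0),m_i\cdot0)$. Proposition 3.4 on the sphere shows that $I_i$ tends to the vertex, so $\Psi([A])\in W^\circ$ for $[A]$ near $p$. It also shows that $B_u(A)\to(B_{u'}(A_0),Z)$ when $[A]\to p$ and $u\to u'$. By Proposition 3.4 on $X$, the tracks of the homotopy accumulate only at the points
$$([\tau(B_u(A_0))],Z).$$

Finally, $B_u(A_0)$ equals $A_0$ outside the balls $|x|\le2\rho$, and its relative Chern numbers on these balls vanish. Hence $B_u(A_0)\to(A_0,0)$ as $\rho\to0$, for any choice of the parameters $u$. By Proposition 3.4 once more, the points above lie in $K$ if $\rho$ is small. Therefore the tracks lie in $V$ for $[A]$ close enough to $p$. $\Box$

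*End of the proof of Theorem 2.1.* Lift the homotopy of Lemma 5.2 to the covering (5.1), starting from the lift $\Psi$ of $\Phi\Psi$. We obtain a continuous map
$$\sigma:V'\cap N\to W^\circ,\qquad\Phi\sigma=\mathrm{id}.$$
Its image is open and closed in $\Phi^{-1}(V'\cap N)$. By Lemma 5.1 and compactness of $W$, we have $\sigma([A])\to w_0$ as $[A]\to p$.

Choose a compact neighbourhood $\Omega\subset\Phi^{-1}(V')$ of $w_0$ which is a product of a ball and of truncated cones. Its top stratum $\Omega^\circ$ is connected by (A1). If $w\in\Omega^\circ$ tends to $w_0$, then $\Phi(w)\to p$ and so $\sigma\Phi(w)\to w_0$. Thus the image of $\sigma$ meets $\Omega^\circ$, and hence contains it. It follows that $\sigma\Phi=\mathrm{id}$ on $\Omega^\circ$.

This proves the theorem on the top strata. Since $p$ was arbitrary, we have also shown that $N$ is dense in $M^U(r,n)$. Moreover, Proposition 4.3 and the remark on cones in the proof of Corollary 2.2 give the following property.

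$(*)$ If two sequences in $N$ converge to the same point $q\in M^U(r,n)$, their terms are eventually joined by paths in $N$ which shrink to $q$ and whose lengths tend to zero.

Now take an open neighbourhood $V''\subset V'$ of $p$ with $\sigma(V''\cap N)\subset\Omega$. The map
$$\Phi:\Omega\cap\Phi^{-1}(V'')\to V''$$
is proper, and it is surjective by density of $N$. Suppose that $w$ and $w'$ have the same image. Approximate them by points $w_j,w_j'\in\Omega^\circ$, join $\Phi(w_j)$ to $\Phi(w_j')$ as in $(*)$, and apply $\sigma$. We get paths from $w_j$ to $w_j'$ whose lengths tend to zero. These lengths dominate the distance between the corresponding orbits of ADHM data, so $w=w'$.

Hence the map is a homeomorphism. Translating $t_0$ to the origin completes the proof. $\Box$

*Proof of Proposition 2.4.* Let $g'$ be close to $g$. By Lemma 3.1, an instanton with $c_2\le n$ for either metric has small $\|F^+\|_\sharp$ for the other. By Uhlenbeck compactness for converging metrics, it satisfies the hypotheses of Lemma 3.2 for one of finitely many ideal instantons of $g$. So (3.3) and (3.4) hold with a uniform $\kappa$ for $g$, and therefore for all nearby metrics. This proves the Technical Condition for $g'$.

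The correction for $g'$ now defines a map $\tau_{g'}:N_g\to N_{g'}$. A $g$-harmonic form satisfies (3.6) for $g'$ with small $\theta$. By Proposition 3.5, $\tau_{g'}$ is a local diffeomorphism with the required distortion. By Proposition 3.4 it is proper, and hence a covering.

Let $g_u$ be the segment from $g$ to $g'$. The homotopies $\tau_g\tau_{g_u}$ and $\tau_{g'}\tau_{g_u}$ show that $\tau_g$ is a homotopy inverse of $\tau_{g'}$. So the covering has one sheet. $\Box$

## 6. Appendix: $L^2$-forms on conical spaces.

The theorem of Cheeger [Ch] is usually stated for metrics adapted to a global piecewise linear or smooth stratified structure. We have not produced such a structure on $M^U(r,n)$, so we prove the version which uses only local charts.

**Definition.** Let $Y$ be a stratified topological pseudomanifold [GM] with strata of even codimension, whose top stratum $Y^\circ$ is an oriented Riemannian manifold. We call $Y$ *conical* if every point of a stratum of codimension $2c>0$ is the centre of a stratified chart
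$$U\simeq Q\times Cone(\Lambda),$$
with $Q$ an open cube and $\Lambda$ compact, which has the following property. On the top strata the chart is a diffeomorphism onto $Q\times(0,1)\times\Lambda^\circ$, and the metric is uniformly equivalent to $db^2+d\varrho^2+\varrho^2g_\Lambda$ for some metric $g_\Lambda$ on $\Lambda^\circ$.

**Theorem 6.1.** *The assertions of Theorem 2.3 hold for every compact conical space.*

*Proof.* The charts provide partitions of unity with bounded differentials, so the sheaves $\mathcal L^k$ are fine. They do not change if the metric is replaced by an equivalent one. Let $Y_c$ be the union of the strata of codimension at most $2c$. On $Y_0=Y^\circ$ the complex $\mathcal L^\bullet$ resolves the constant sheaf. We argue by induction on $c$.

*Step 1.* Assume (a) on $Y_{c-1}$. Take a chart $U$ in codimension $2c$, and put $U^*=Q\times(0,1)\times\Lambda$.

For a variable $x$ in an interval, and a smooth compactly supported $\phi$ of integral one, consider the operator
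$$\alpha\mapsto\int\phi(x_0)\Big(\int_{x_0}^x\iota_{\partial_x}\alpha\Big)dx_0. \tag{6.1}$$
It is continuous in $L^2_{loc}$. It is a homotopy between the identity and the $\phi$-average of the part of $\alpha$ which does not contain $dx$. Applying it to each variable of $Q\times(0,1)$, we obtain
$$H^*(\mathcal L^\bullet(U^*))=H^*_{(2)}(\Lambda^\circ).$$
By induction the left side is $IH^*(U^*)=IH^*(\Lambda)$, which is finite-dimensional. Hence the maximal differential $d_\Lambda$ has closed range. The Hodge decomposition gives a bounded operator $h$ of degree $-1$, preserving the domain, with
$$d_\Lambda h+hd_\Lambda=1-P.$$
Here $P$ is the orthogonal projection onto a finite-dimensional space $\mathcal H=\bigoplus\mathcal H^k$ of closed forms representing $H^*_{(2)}(\Lambda^\circ)$.

*Step 2.* Extend $h$ and $P$ to $\mathcal L^\bullet(U^*)$ with the usual sign rule. Then $dh+hd=1-P$ and $dP=Pd$. To check such identities one mollifies in $b$ and $\varrho$, after which the coefficients are smooth functions with values in the domain of $d_\Lambda$.

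The component of a form of degree $k$ along $\Lambda$ is measured with the weight
$$\varrho^\nu\,d\varrho\,db,\qquad\nu=2c-1-2k.$$
Since $h$ lowers $k$ by one, $\|h\alpha/\varrho\|\le C\|\alpha\|$.

On forms with values in $\mathcal H^k$ define an operator $H$ as follows. If $k<c$, so that $\nu\ge1$, let $H$ be the operator (6.1) in the variable $\varrho$, with $\phi$ supported in $(1/2,3/4)$. If $k\ge c$, so that $\nu\le-1$, let $H\alpha=\int_0^\varrho\iota_{\partial_\varrho}\alpha$.

In the second case $dH+Hd=1$ on $\mathcal L^\bullet(U)$. Indeed, after mollifying in $b$, the part of $\alpha$ without $d\varrho$ has an integrable $\varrho$-derivative. So it has a limit at $\varrho=0$, and this limit is zero because $\varrho^\nu$ is not integrable.

Put $w=\varrho\log(e/\varrho)$. Hardy's inequality gives $\|H\alpha/w\|\le C\|\alpha\|$ in all cases. The logarithm is needed only for $\nu=1$, where one applies the inequality in the variable $\log(e/\varrho)$. Therefore $R=h+HP$ preserves $\mathcal L^\bullet(U)$ and satisfies
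$$dR+Rd=1-\Pi,\qquad\|R\alpha/w\|\le C\|\alpha\|. \tag{6.2}$$
Here $\Pi$ is a projection onto the subcomplex $\mathcal L^\bullet(Q)\otimes\bigoplus_{k<c}\mathcal H^k$, and it annihilates forms supported in $\varrho<1/2$.

So $H^k(\mathcal L^\bullet(U))$ vanishes for $k\ge c$, and restricts isomorphically to $H^k(\mathcal L^\bullet(U^*))$ for $k<c$. If $j$ is the inclusion of $Y_{c-1}$ in $Y_c$, this means that
$$\mathcal L^\bullet|_{Y_c}\simeq\tau_{\le c-1}Rj_*(\mathcal L^\bullet|_{Y_{c-1}}).$$
This is Deligne's formula for the middle perversity [GM], and (a) is proved.

*Step 3.* We show that every $\alpha\in Dom(d)$ with compact support in $Y_c$ is a limit, in the graph norm, of smooth forms with compact support in $Y^\circ$. For $c=0$ one mollifies. For $c>0$, a partition of unity reduces us to a form supported in the part $\varrho<1/2$ of a chart.

Since $\int_0d\varrho/w=\infty$, for every $\eta>0$ there is a cut-off $\chi(\varrho)$ which equals $1$ near $0$, is supported in $\varrho<\eta$, and satisfies $w|\chi'|\le\eta$. Put
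$$\alpha_\chi=d(\chi R\alpha)+\chi R\,d\alpha=\chi\alpha+d\chi\wedge R\alpha.$$
Then $d\alpha_\chi=\chi\,d\alpha+d\chi\wedge R\,d\alpha$. By (6.2), $\alpha_\chi\to0$ in the graph norm as $\eta\to0$. The form $\alpha-\alpha_\chi$ has compact support in $Y_{c-1}$, so (b) follows by induction. In particular, one may integrate by parts in $Dom(d)$.

*Step 4.* Let $\alpha_j$ and $\beta_j$ be bounded sequences in $Dom(d)$ of complementary degrees. Suppose that $\alpha_j\to0$ weakly, and that the $\alpha_j$ are supported in a fixed compact subset of $Y_c$. We claim that $\int\alpha_j\wedge\beta_j\to0$.

For $c=0$ this is the div-curl lemma of Murat and Tartar. For $c>0$ we again reduce to a chart. For fixed $\chi$, the inductive hypothesis applies to the forms $\alpha_j-(\alpha_j)_\chi$. For the remaining part, integration by parts and (6.2) give
$$\int(\alpha_j)_\chi\wedge\beta_j=\pm\int\chi R\alpha_j\wedge d\beta_j+\int\chi R\,d\alpha_j\wedge\beta_j=O(w(\eta)),$$
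uniformly in $j$. Letting $\eta\to0$ proves the claim.

Now let $\alpha_j$ be bounded in $Dom(d)\cap Dom(d^*)$ and tend weakly to zero. Taking $\beta_j=*\bar\alpha_j$, we get $\|\alpha_j\|\to0$. So this domain embeds compactly in $L^2$, which is (c).

By (c), the $L^2$-cohomology is represented by the kernel of the Laplacian. By (b), this kernel consists of all closed and coclosed $L^2$-forms. $\Box$
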